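\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem*{unnumbered}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{question}{Question}

\newcommand{\Fq}{{\mathbb F_q}}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\AAA}{\mathfrak A}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\perf}{^{\mathrm{perf}}}
\newcommand{\step}[1]{\medskip\noindent{\em Step #1:} }

\begin{document}

\title[Tate Modules of Anderson Motives]{Subexponential Ramification and Tate Modules of Anderson Motives}
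\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be the ring of elements of a global function field $K$ that are regular away from one place, let $\qq$ be a nonzero prime of $A$, and let $L$ be a finite extension of $K$.
We determine which semisimple representations $G_L\to\GL_r(K_\qq)$ are Tate modules of effective Anderson $A$-motives, up to multiplicity and purely inseparable base change.
Besides the evident conditions on Frobenius eigenvalues, one needs only that the logarithmic root discriminant modulo $\qq^k$ grow subexponentially in $k$.
This is an analogue of the Fontaine--Mazur conjecture, valid in every rank, and it becomes false if exponential growth is allowed.
The proof applies a noncommutative Borel--Dwork criterion to the operators adjoint to Frobenius.
As applications, we place such representations in compatible systems, and we give a criterion for a compatible system to come from a Drinfeld module.
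\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a global function field of characteristic $p$ with constant field $\Fq$, and let $A\subset K$ be the ring of functions regular away from a fixed place $\infty$.
Let $L$ be a finite extension of $K$, with absolute Galois group $G_L$.
Recall that a Drinfeld $A$-module of rank $r$ over $L$ has a rational Tate module $V_\qq$ at each nonzero prime $\qq$ of $A$.
This is an $r$-dimensional representation of $G_L$ over the completion $K_\qq$.
The $A$-motives of Anderson~\cite{An1}, which generalize Drinfeld modules much as motives generalize elliptic curves, have Tate modules too.

A good deal is known about these representations.
Poonen~\cite{Po} identified the dual of the Tate module of a Drinfeld module with the Tate module of its adjoint, a duality found independently by Taguchi.
Taguchi~\cite{Tag} and Tamagawa~\cite{Tam} proved the Tate conjecture, and Stalder~\cite{St} proved the semisimplicity conjecture.
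Each of these results starts from a motive.
The opposite problem is to recognize, among all Galois representations, those that come from motives.
Over number fields this is the subject of the conjecture of Fontaine and Mazur~\cite{FM}.
We solve it for effective $A$-motives.

Let $\rho:G_L\to\GL_r(K_\qq)$ be continuous and unramified outside a finite set.
For an unramified place $x\nmid\infty$ of $L$, let $F_x$ be an arithmetic Frobenius, let $\pp_x$ be the prime of $A$ below $x$, and put
$$P_x(X)=\det(1-X\rho(F_x)).$$
Choose a stable lattice, and let $L_k$ be the extension of $L$ cut out by its reduction modulo $\qq^k$.
Let $\delta_k$ be the degree of the discriminant of $L_k/L$ divided by $[L_k:L]$.

\begin{unnumbered}
Suppose $\rho$ is semisimple.
Then some multiple $\rho^{\oplus m}$ is the Tate module of an effective $A$-motive over a finite purely inseparable extension of $L$ if and only if the following hold.
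\begin{enumerate}
\item[(i)] For almost all $x$, $P_x\in A[X]$, and its leading coefficient generates a power of $\pp_x$.
\item[(ii)] There is a constant $b$ such that for almost all $x$, every eigenvalue $\alpha$ of $\rho(F_x)$ satisfies $|\alpha|_\infty\le q^{b\deg x}$.
\item[(iii)] $\log(1+\delta_k)=o(k)$.
\end{enumerate}
\end{unnumbered}

Inseparable extensions appear because they do not change $G_L$.
The multiplicity $m$ has the same origin as for abelian surfaces with quaternionic multiplication.
The hypotheses involve a single prime $\qq$, and they include no analogue of the de Rham condition.
Over a number field, the counterpart of~(iii) always holds, by a theorem of Sen~\cite{Sen}.
Here it is a real restriction: we construct representations that satisfy (i) and~(ii), have $\delta_k=O(kq^k)$, and come from no motive.

The closest earlier result is due to B\"ockle~\cite{Bo}, who followed the method of Khare~\cite{Kh}.
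He showed that strictly compatible systems of semisimple {\em abelian} mod $\pp$ representations come from Hecke characters.
His proof uses class field theory and infinitely many primes.
There is also a local theory of crystalline representations in equal characteristic; see~\cite{GL} and~\cite{HK}.
We know of no earlier global result for nonabelian representations.

Here is the method.
A representation corresponds to a Frobenius matrix whose entries are $\qq$-adic limits of functions on the curve of $L$, and we must make this matrix algebraic.
As in~\cite{Po}, we pass to the adjoint.
Since $L$ is imperfect, the inverse of Frobenius splits into $q$ Cartier operators, the ones familiar from Christol's theorem~\cite{Ch}.
Condition~(iii) makes them compact.
Anderson's trace formula~\cite{An2} then shows that the Fredholm determinants of all words in these operators have coefficients in $K$, of height linear in the length.
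For one operator, the argument of Borel and Dwork~\cite{Dw} would give the rationality of an $L$-function.
We prove a version for noncommuting operators, which gives much more: a finite-dimensional invariant subspace.
The motive is built from this subspace.

Decay conditions on Frobenius matrices were introduced by Dwork and Sperber~\cite{DS}.
Taguchi and Wan~\cite{TW} used them in our setting to continue $L$-functions, and Kramer-Miller~\cite{KM} related them to ramification for $F$-isocrystals.

Sections \ref{rings}--\ref{criterion} develop the tools.
The main results are stated in Section~\ref{models} and proved in Section~\ref{proofs}.
We then treat Drinfeld modules, give the example of exponential growth, and ask some questions.

\section{The rings $\hat R$ and $R^\dagger$}
\label{rings}

Until further notice, $K$ and $L$ are any two global function fields containing $\Fq$, with no relation between them.
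Tensor products are over $\Fq$.
Fix a place $v$ of $K$, with completion $E$ and valuation ring $\OO=\F_v[[\pi]]$.
Let $Y$ be the curve of $L$, let $U=\Spec R$ be a dense affine open subset, and let $S$ be the reduced divisor $Y\setminus U$.
We shrink $U$ whenever convenient.
In particular, we fix $\theta\in R$ such that $d\theta$ generates $\Omega_R$.

For a commutative $\Fq$-algebra $\Lambda$, let $\sigma$ act on $R\otimes\Lambda$ by $f\otimes\lambda\mapsto f^q\otimes\lambda$.
A {\em $\tau$-module} over $R\otimes\Lambda$ is a finitely generated projective module $M$ with a $\sigma$-semilinear endomorphism $\tau$.
For a closed point $x\in U$ of degree $n$, the map $\tau^n$ is linear on the fiber $M_x$, and we put $P_x(M,X)=\det(1-X\tau^n\mid M_x)$.
This lies in $\Lambda[X]$, and $P_x(M,X^n)=\det_\Lambda(1-X\tau\mid M_x)$; see~\cite{BP}.
Adding a complement on which $\tau=0$ makes $M$ free without changing $P_x$.
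Then $M$ consists of row vectors $h$, with $\tau(h)=\sigma(h)\Phi$ for a square matrix $\Phi$, and
$$P_x(\Phi,X)=\det(1-X\Phi_n(x)),\qquad \Phi_n=\sigma^{n-1}(\Phi)\cdots\sigma(\Phi)\Phi.$$

Let $\tilde R$ be the integral closure of $R$ in the maximal extension of $L$ unramified over $U$.
For $f\in\tilde R$, let $\deg f$ be the least real $d\ge0$ such that $f$ has valuation at least $-d$ at every place above $S$, the valuations being normalized on $L$.
We extend $\deg$ to $\tilde R\otimes\Lambda$ and to matrices by taking maxima.
Let $R_d=H^0(Y,\OO_Y(dS))$.

Put $\hat R=(R\otimes\F_v)[[\pi]]$, and let $\|\;\|_0$ be the $\pi$-adic norm on $\hat R[1/\pi]$.
Let $R^\dagger$ consist of the series $\sum f_k\pi^k\in\hat R$ with $\log(1+\deg f_k)=o(k)$.
Define $\tilde R^\dagger$ in the same way.
These are $\sigma$-stable rings.
A matrix over either ring is invertible as soon as it is invertible modulo $\pi$, as the geometric series shows.

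We recall the correspondence of Katz and Fontaine (\cite[\S4.1]{Ka}, \cite{Fo2}).
For $\Phi\in\GL_r(\hat R)$ there is an invertible matrix $Z$ over $(\tilde R\otimes\F_v)[[\pi]]$ with $\sigma(Z)=\Phi Z$.
The rule $\gamma(Z)=Z\rho(\gamma)$ defines a continuous representation $\rho:\pi_1(U)\to\GL_r(\OO)$, which we call the {\em representation of $\Phi$}.
Since $\Phi_n=\sigma^n(Z)Z^{-1}$, we have $P_x(\Phi,X)=\det(1-X\rho(F_x))$.
If $\Fq$ is the constant field of $L$, then $\hat L=(L\otimes\F_v)((\pi))$ is a field, and the $\tau$-stable subspaces of $\hat L^r$ correspond bijectively to the subrepresentations of $\rho$ over $E$.

\begin{defn}
For a finite separable extension $L'/L$, let $\delta(L'/L)$ be the degree of its discriminant divided by $[L':L]$.
Given a continuous, finitely ramified representation $\rho$ of $G_L$ over $E$ and a stable lattice, let $L_k$ be the field cut out modulo $\pi^k$, and put $\delta_k=\delta(L_k/L)$.
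We call $\rho$ {\em subexponential} if $\log(1+\delta_k)=o(k)$.
\end{defn}

Since $\delta$ increases in towers, this property is independent of the lattice and passes to subquotients.

\begin{lemma}
\label{traceone}
If $L'/L$ is finite, Galois and unramified over $U$, there is $z\in\tilde R\cap L'$ with $\Tr_{L'/L}z=1$ and $\deg z\le c\,(1+\delta(L'/L))$, where $c$ depends only on $U$.
\end{lemma}

\begin{proof}
We may take $\Fq$ to be the constant field of $L$.
Let $g$ be the genus of $Y$, let $f:Y'\to Y$ be the cover, and put $n=\lceil\delta(L'/L)\rceil+2g$.
By the Hurwitz formula, $H^1(Y',f^*\OO(nS-y))=0$ for every geometric point $y$ of $Y$.
Hence $f_*f^*\OO(nS)$ is generated by global sections.
Its image under the trace is a line bundle $\mathcal M=\OO(nS-S')$, with $S'\ge0$ supported on $S$.
This bundle is generated by the space $H$ of traces of global sections, so $\deg S'\le n\deg S$.

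Put $n'=n\deg S+2g$.
Then $1\in H^0(\mathcal M(n'S))$ and $H^1(\mathcal M^{-1}(n'S))=0$.
By the base point free pencil trick over $\overline\F_q$, the map $H\otimes R_{n'}\to H^0(\mathcal M(n'S))$ is onto.
So $1$ is the trace of an element of degree at most $n+n'$.
\end{proof}

\begin{prop}
\label{dagger}
If $\rho$ is subexponential, then after shrinking $U$ it is the representation of some $\Phi\in\GL_r(R^\dagger)$.
\end{prop}

\begin{proof}
We construct invertible matrices $Z_k$ over $(\tilde R\cap L_k)\otimes\OO/\pi^k$ with $\gamma(Z_k)=Z_k\rho(\gamma)$.
Hilbert's Theorem~90 gives $Z_1$, after shrinking $U$.
Given $Z_k$, lift it to $Z'$ modulo $\pi^{k+1}$ by taking the new coefficient to be zero.
Apply Lemma~\ref{traceone} to $L_{k+1}$ to get $z$, and put
$$Z_{k+1}=\sum_{\gamma\in\Gal(L_{k+1}/L)}\gamma(z)\,\gamma(Z')\,\rho(\gamma)^{-1}.$$
This transforms correctly and reduces to $Z_k$.
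Also $\deg Z_{k+1}\le\deg Z_k+c(1+\delta_{k+1})$.
So the limit $Z$ lies in $\GL_r(\tilde R^\dagger)$, and $\Phi=\sigma(Z)Z^{-1}$ is Galois invariant.
\end{proof}

The converse uses the lifting argument of Fontaine~\cite{Fo1}.

\begin{prop}
\label{different}
Let $\Phi\in\GL_r(\hat R)$, and suppose $\Phi$ and $\Phi^{-1}$ have degree at most $h_k$ modulo $\pi^k$.
Then the representation of $\Phi$ has $\delta_k=O(1+h_k)$.
\end{prop}

\begin{proof}
In an $\Fq$-basis of $\OO/\pi^k$, the field $L_k$ is the splitting field of a system $\sigma(z)=\Psi z$, where $\Psi$ is invertible over $R$ and $\deg\Psi^{\pm1}\le h=\lceil h_k\rceil$.
Fix $x\in S$.
Let $F$ be the completed maximal unramified extension of $L_x$, with uniformizer $\varpi$, and let $F'=FL_k$.
Rescaling $z$ by $\varpi^h$, we may assume that $\Psi$ and $\varpi^s\Psi^{-1}$ are integral, where $s=qh$.
If $Z$ is a fundamental matrix of solutions, then $Z$ and $\varpi^sZ^{-1}$ are integral.

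Suppose the different of $F'/F$ has valuation at least $n=2s+2$.
Let $F'/F$ be defined by an Eisenstein polynomial $\sum f_iX^i$.
The nonzero terms of its derivative at a root have distinct valuations, so $\varpi^n$ divides $f_i$ whenever $p\nmid i$.
Deleting these terms gives an inseparable extension $F''/F$ of the same degree, with $\OO_{F''}/\varpi^n\cong\OO_{F'}/\varpi^n$ over $\OO_F$.
So there are matrices $Z_1,Z_2$ over $\OO_{F''}$ with $\sigma(Z_1)\equiv\Psi Z_1$ and $Z_1Z_2\equiv\varpi^s$ modulo $\varpi^n$.
Iterating $Z\mapsto\Psi^{-1}\sigma(Z)$ from $Z_1$ converges to an exact solution congruent to $Z_1$ modulo $\varpi^{n-s}$, and this solution is invertible over $F''$.
Hence $F'$ embeds in $F''$, which is absurd.
So the different has valuation less than $2qh+2$ at each $x\in S$.
\end{proof}

\section{Adjoints and the trace formula}
\label{adjoints}

Each $f\in R\otimes\Lambda$ can be written uniquely as
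$$f=\sum_{j=0}^{q-1}\theta^j\sigma(\kappa_jf).$$
The maps $\kappa_j$ are $\Lambda$-linear, and $(\kappa_jf)\,d\theta$ is the Cartier transform of $\theta^{q-1-j}f\,d\theta$.
Hence $\deg\kappa_jf\le(\deg f)/q+c_0$ for a constant $c_0$.
Given an $r\times r$ matrix $\Phi$, define the {\em adjoint operators} $T_0,\dots,T_{q-1}$ on column vectors by $T_jg=\kappa_j(\Phi g)$.
Thus
\begin{equation}
\label{expand}
\Phi g=\sum_j\theta^j\sigma(T_jg).
\end{equation}
A {\em word} $w$ is a formal product of the $T_j$, and $|w|$ is its length.
We use the same letter for the corresponding operator.
A subspace is {\em stable} if every $T_j$ preserves it.

Suppose $\Phi$ has entries in $R\otimes\Lambda$, and put $N_d=(R_d\otimes\Lambda)^r$.
For all large $d$, each $T_j$ maps $N_{d+1}$ into $N_d$.
We call such an $N_d$ a {\em nucleus}.
For a nonempty word $w$, the polynomial $\det(1-Xw\mid N_d)$ is the same for all nuclei.
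Anderson's trace formula (\cite{An2}, \cite[Ch.~8]{BP}) states that
\begin{equation}
\label{anderson}
\det(1-XT_{q-1}\mid N_d)=\prod_{x\in U}P_x(\Phi,X^{\deg x})^{-1}.
\end{equation}
(Each coefficient gives a polynomial identity in the coefficients of $\Phi$, so the case where $\Lambda$ is a finite field implies the general case.)

\begin{prop}
\label{words}
Give the coefficient of $X^i$ in $P_x(\Phi,X)$ the weight $i\deg x$.
For a nonempty word $w$, the coefficient of $X^i$ in $\det(1-Xw\mid N_d)$ is an $\Fq$-linear combination of products of such coefficients, each product having total weight $i|w|$.
\end{prop}

\begin{proof}
If $w=T_{j_n}\cdots T_{j_1}$, then $wg=\kappa_{q-1}^n(\theta^J\Phi_ng)$, where $J=\sum_i(q-1-j_i)q^{i-1}$.
Apply~\eqref{anderson} over the ground field $\F_{q^n}$ to the matrix $\theta^J\Phi_n$.
A point $y$ of degree $s$ over $\F_{q^n}$, lying above $x$, contributes $\det(1-cX^s\Phi_{ns}(y))^{-1}$ for some $c\in\F_{q^n}$.
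Here $\Phi_{ns}(y)$ is the $(ns/\deg x)$-th power of $\Phi_{\deg x}(y)$.
This proves the claim with $\F_{q^n}$-linear combinations.
Now apply an $\Fq$-linear retraction $\F_{q^n}\to\Fq$.
\end{proof}

We use Serre's theory of compact operators (\cite{Se}, \cite[\S\S2--3]{Bu}).
Our Banach spaces have orthonormal bases.
A compact operator $a$ has an entire Fredholm determinant $\det(1-Xa)=\sum(-1)^ic_i(a)X^i$.
It satisfies $c_i(aa')=c_i(a'a)$ and
\begin{equation}
\label{continuity}
|c_i(a)-c_i(a')|\le\|a-a'\|\max(\|a\|,\|a'\|)^{i-1}.
\end{equation}
We call $a$ {\em quasi-nilpotent} if $\|a^k\|^{1/k}\to0$.
If $\det(1-Xa)$ is a polynomial, the space splits as $B_1\oplus B_0$, where $B_1$ is finite-dimensional, $a$ is invertible on $B_1$ and has the same determinant there, and $a$ is quasi-nilpotent on $B_0$.
The projector onto $B_1$ lies in the closure of $aE[a]$.
We call it the {\em Riesz projector} of $a$.

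\begin{prop}
\label{banach}
Let $\Phi\in\GL_r(R^\dagger)$.
There is a nonzero Banach space $B\subset R^\dagger[1/\pi]^r$ over $E$, with a norm of the same form in each of the $r$ coordinates, such that:
\begin{enumerate}
\item The $T_j$ are compact operators on $B$.
\item Proposition~\ref{words} holds for the Fredholm determinants on $B$.
\item Every nonzero closed stable subspace of $B$ contains a minimal one, and on the latter some word is not quasi-nilpotent.
\end{enumerate}
\end{prop}

\begin{proof}
Choose an $\Fq$-basis of $R$ containing a basis of each $R_d$.
Let $(b_i)$ be the resulting basis of $R^r$, and put $d_i=\deg b_i$.
Let $\nu(d)$ be the largest integer $k\le d$ such that $\Phi$ has degree at most $d$ modulo $\pi^k$.
Then $\nu(d)/\log d\to\infty$.
For $d\ge2$ put
$$\epsilon(d)=\inf_{d'\ge d}\frac{\nu(d'/3)}{2\log d'},\qquad\mu(d)=\lfloor\epsilon(d)\log d\rfloor,$$
and put $\mu(d)=0$ for $d<2$.
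Then $\mu$ is nondecreasing and $\mu(d)\le\nu(d/3)/2$.
Moreover $\mu(d)/\log d$ and $\mu(4d/3)-\mu(d)$ tend to infinity.
Let $B$ be the space with orthonormal basis $(\pi^{\mu(d_i)}b_i)$.
It lies in $R^\dagger[1/\pi]^r$, and its norm satisfies $\|\;\|\ge\|\;\|_0$.

\medskip\noindent{\em Proof of (1):}
Let $(t_{li})$ be the matrix of $T_j$ in the basis $(b_i)$; its entries are in $\OO$.
In the orthonormal basis, the entry in row $l$ and column $i$ has valuation $v(t_{li})+\mu(d_i)-\mu(d)$, where $d=d_l$.
If $d_i\ge4d/3$, this is at least $\mu(4d/3)-\mu(d)$.
If $d_i<4d/3$, then modulo $\pi^{\nu(d/3)}$ the vector $T_jb_i$ has degree at most $5d/(3q)+c_0$, which is less than $d$ when $d$ is large.
The valuation is then at least $\nu(d/3)-\mu(d)\ge\nu(d/3)/2$.
So the rows are bounded and tend to zero uniformly, which means that $T_j$ is compact.

\medskip\noindent{\em Proof of (2):}
The coefficient $c_i(w)$ is a sum of principal minors, which can be computed in the basis $(b_i)$.
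Modulo $\pi^k$, the matrix of $w$ is strictly triangular outside a nucleus.
So Proposition~\ref{words} with $\Lambda=\OO/\pi^k$ gives the claim modulo $\pi^k$ for every $k$.
There are only finitely many combinations of the stated form, so one of them equals $c_i(w)$.

\medskip\noindent{\em Proof of (3):}
Since $\Phi\in\GL_r(\hat R)$, equation~\eqref{expand} gives $\max_j\|T_jg\|_0=\|g\|_0$.
Treating finitely many rows separately in the proof of~(1), we also get an inequality of Lasota--Yorke type,
$$\|T_jg\|\le\max(|\pi|\,\|g\|,\;C\|g\|_0).$$
Let $\Sigma$ be the set of $g$ with $\|g\|_0=1$ in the closure of $\bigcup_jT_j(\{h:\|h\|\le C\})$.
It is compact, since $E$ is locally compact.
Starting from any $g_0$ with $\|g_0\|_0=1$, we can choose $g_{n+1}=T_{j_n}g_n$ with $\|g_{n+1}\|_0=1$, and then $g_n\in\Sigma$ for large $n$.
So every nonzero stable subspace meets $\Sigma$.
By compactness and Zorn's lemma, minimal closed ones exist.

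Take $g_0$ in a minimal one.
By compactness, two of the $g_n$ are close, so $\|wg-g\|_0<1=\|g\|_0$ for some $g=g_n$ and some nonempty word $w$.
Then $\|w^kg\|\ge\|w^kg\|_0=1$ for all $k$.
\end{proof}

\section{A rationality criterion for compact operators}
\label{criterion}

For an effective divisor $D$ of a finite extension $K'\subset\overline E$ of $K$, let $\LL(D)\subset K'$ be its Riemann--Roch space.
By the product formula, there is $\eta>0$ such that
\begin{equation}
\label{liouville}
0\ne\alpha\in\LL(nD)\implies|\alpha|\ge\eta^n.
\end{equation}
We say that a function $f$ from words to $\overline E$ has {\em linear height} if there are $K'$ and $D$ such that $f(w)\in\LL((|w|+1)D)$ for all $w$.

In this section the $T_j$ are arbitrary compact operators.
For a series in noncommuting variables, finite rank of the Hankel matrix is equivalent to rationality~\cite{Fl}.
So the next result is a noncommutative form of the Borel--Dwork theorem.

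\begin{prop}
\label{hankel}
Let the $T_j$ act compactly on a Banach space $B$ over a finite extension of $E$.
Let $b\in B$, and let $\varphi$ be a continuous linear form on $B$.
If $f(w)=\varphi(wb)$ has linear height, then the matrix $(f(uw))_{u,w}$ has finite rank.
\end{prop}

\begin{proof}
Choose $D$ for $f$, and fix $\epsilon<\eta$, with $\eta\le1$ as in~\eqref{liouville}.
Let $W_l$ be the span of the $wb$ with $|w|<l$, and let $B'$ be the closure of $\bigcup W_l$.
By compactness, there is $l_0$ such that $\dist(T_jy,W_{l_0})\le\epsilon\|y\|$ for all $y\in B'$ and all $j$.
Since $T_jW_l\subset W_{l+1}$, it follows that $\dist(T_jy,W_{l+1})\le\epsilon\dist(y,W_l)$ for $l\ge l_0$.
Hence there is $C$ such that each $wb$ is within $C\epsilon^{|w|}$ of $W_{|w|}$.
The transposes of the $T_j$ are also compact.
So, after enlarging $C$, each form $\varphi\circ u$ is within $C\epsilon^{|u|}$ of the span of the $\varphi\circ u'$ with $|u'|<|u|$.

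Suppose the rank is infinite.
List the words in order of length, and let $w_1,w_2,\dots$ index the columns that are not combinations of earlier columns.
Fix $k$.
In the submatrix with columns $w_1,\dots,w_k$, let $u_1,\dots,u_k$ index the rows that are not combinations of earlier rows.
Then $\Delta=\det(f(u_iw_j))$ is nonzero.
Put $\ell=\sum|u_i|+\sum|w_j|$.
Since $\Delta\in\LL((\ell+k)D)$, we have $|\Delta|\ge\eta^{\ell+k}$.

On the other hand, changing $w_jb$ by an element of $W_{|w_j|}$ adds a combination of earlier chosen columns to the $j$-th column.
The same holds for rows.
So $\Delta=\det(\varphi_i(y_j))$, with $\|\varphi_i\|\le C\epsilon^{|u_i|}$ and $\|y_j\|\le C\epsilon^{|w_j|}$, and $|\Delta|\le C^{2k}\epsilon^\ell$.
There are finitely many words of each length, so $\ell/k\to\infty$ as $k\to\infty$.
The two bounds are then incompatible.
\end{proof}

The trace formula controls determinants rather than matrix coefficients.
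The next theorem bridges this gap.

\begin{theorem}
\label{finite}
Let the $T_j$ act compactly on a Banach space $B$ over $E$.
Suppose there is an effective divisor $D$ of $K$ such that $c_i(w)\in\LL(i|w|D)$ for all $i$ and all nonempty words $w$.
Let $W$ be a minimal nonzero closed stable subspace on which some word is not quasi-nilpotent.
Then $W$ is finite-dimensional.
\end{theorem}

\begin{proof}
Let $\AAA$ be the closed $E$-span of all words in $\End(B)$, and let $\AAA^+$ be that of the nonempty words.

\step1 If $a$ is a $K$-linear combination of nonempty words, there is $D'$ such that $c_i(a^kw)\in\LL(i(k+|w|)D')$ for all $i$, all $k\ge1$, and all words $w$.
Moreover $\det(1-Xa)\in K[X]$.

\medskip\noindent
Amitsur's formula~\cite{Am} expresses $c_i(a_1+\dots+a_s)$ as an integer combination of products $\prod_tc_{i_t}(m_t)$, where the $m_t$ are monomials in the $a$'s and $\sum i_t\deg m_t=i$.
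It extends to compact operators by~\eqref{continuity}.
Now $a^kw$ is a combination of words of length $O(k)+|w|$, with coefficients in $\LL(kD_1)$ for a fixed $D_1$.
This gives the first claim.
Since $\det(1-Xa)$ is entire, \eqref{liouville} forces $c_i(a)=0$ for large $i$.

\step2 There is $a$ as in Step~1 such that $a^{p^k}$ converges to an idempotent $P$ of finite rank, for which $PW\ne0$ and $P\AAA P$ is a local ring.

\medskip\noindent
The Riesz projector of a word that is not quasi-nilpotent on $W$ is nonzero on $W$.
Among the idempotents of finite rank in $\AAA^+$ that are nonzero on $W$, choose $P'$ of least rank.
Since $K$ is dense in $E$, we can choose $a$ as close to $P'$ as we like.
Then $a^p-a$ and $a^2-a$ are small.
As $a^{p^{k+1}}-a^{p^k}=(a^p-a)^{p^k}$, the sequence $a^{p^k}$ converges to an idempotent $P\in\AAA^+$, and we may assume $\|P-P'\|<1$.
So $P$ is injective on $P'B$, and $P'$ is injective on $PB$.
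Thus $P$ has the same rank as $P'$ and is nonzero on $W$.
By minimality, the finite-dimensional algebra $P\AAA P$ has no idempotents other than $0$ and $P$, so it is local.

\step3 For $1\le i\le\operatorname{rank}P$, the function $w\mapsto c_i(PwP)$ has linear height.

\medskip\noindent
Let $P_1$ be the Riesz projector of $a$, let $B_1$ be its image, and put
$$t_k=c_i(a^kw),\qquad t'_k=c_i(a^kP_1w),\qquad s_k=t_k-t'_k.$$
By~\eqref{continuity}, $|s_k|\le C^{k+|w|}\|a^k(1-P_1)\|$ for $k\ge1$, with $C$ independent of $k$ and $w$.
Also $t'_k$ is the trace of $(\bigwedge^ia)^k\bigwedge^i(P_1wP_1)$ on $\bigwedge^iB_1$.
So $(t'_k)_{k\ge0}$ satisfies the linear recurrence given by the characteristic polynomial $Q=\sum Q_jX^j$ of $\bigwedge^ia$ on this space.
By Step~1, $Q\in K[X]$, and $Q(0)\ne0$.
Therefore
$$\sum_jQ_js_{k+j}=\sum_jQ_jt_{k+j}\in\LL((k+|w|)D'')$$
for a fixed $D''$.
Since $\|a^k(1-P_1)\|^{1/k}\to0$, inequality~\eqref{liouville} makes this sum vanish for $k\ge k_0=|w|+k_1$, where $k_1$ is independent of $w$.
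From $k_0$ on, $(s_k)$ satisfies an invertible linear recurrence and decays faster than every geometric progression.
So $t'_k=t_k$ for $k\ge k_0$.

Let $H$ be the companion matrix of $Q$, which is invertible over $K$.
Let $y_k$ be the column $(t'_k,\dots,t'_{k+\deg Q-1})$, so that $y_{k+1}=Hy_k$.
By Step~1, the entries of $y_0=H^{-k_0}y_{k_0}$ have linear height as functions of $w$.
Because $a^{p^k}$ converges to an idempotent, each root of $Q$ is either of absolute value less than~$1$ or congruent to~$1$.
So $H^{p^k}$ converges to a spectral projector $H_\infty$ of $H$, whose entries are algebraic over $K$.
Finally $c_i(PwP)=c_i(Pw)=\lim t'_{p^k}$ is the first entry of $H_\infty y_0$.

\step4 The theorem holds.

\medskip\noindent
Put $\mathfrak C=P\AAA P$.
Let $V_1,V_2,\dots$ be the distinct composition factors of the $\mathfrak C$-module $PB\otimes_E\overline E$, with multiplicities $m_1,m_2,\dots$.
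Let $p^e$ be the largest power of $p$ dividing all the $m_j$, and put
$$\chi(c)=\sum_j(m_j/p^e)\tr(c\mid V_j)\qquad(c\in\mathfrak C).$$
This is $E$-linear, and it is nonzero by linear independence of irreducible characters.
Comparing coefficients in $\det(1-Xc)=(1-\chi(c)X+\cdots)^{p^e}$ gives $\chi(c)^{p^e}=c_{p^e}(c)$.
So $f(w)=\chi(PwP)$ takes values in $E'=E^{1/p^e}$, and it has linear height by Step~3.
It is a matrix coefficient of the $T_j$ on a finite sum of copies of $B\otimes_EE'$.
By Proposition~\ref{hankel}, $(f(uw))$ has finite rank.
By linearity and continuity, the left ideal
$$J=\{j\in\AAA:\chi(PujP)=0\text{ for all }u\in\AAA\}$$
therefore has finite codimension in $\AAA$.

Now $PJP$ is a left ideal of $\mathfrak C$ killed by $\chi$.
It is proper, so it lies in the radical.
Choose a nonzero $z\in PW$ killed by the radical.
If $Jz$ were nonzero, it would be dense in $W$ by minimality, contradicting $PJz=PJPz=0$.
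Hence $Jz=0$.
So $\AAA z$ is finite-dimensional, and it equals $W$.
\end{proof}

\section{Models and motives}
\label{models}

We now state the main results, deferring the proofs to Section~\ref{proofs}.
The first still assumes no relation between $K$ and $L$.

\begin{theorem}
\label{algebraic}
Let $\rho:G_L\to\GL_r(E)$ be continuous, finitely ramified and subexponential.
Suppose there is an effective divisor $D$ of $K$ such that for almost all $x$, the coefficient of $X^i$ in $P_x=\det(1-X\rho(F_x))$ lies in $\LL(i\deg(x)D)$ for all $i$.
Then after shrinking $U$, there are $m\ge1$ and a $\tau$-module $M$ over $R\otimes K$ with $P_x(M)=P_x^m$ for all $x\in U$.
\end{theorem}

For the remaining results, $K$, $A$, $L$ and $\qq$ are as in the introduction, and $|a|_\infty=\#(A/a)$.
Bounds on $|\alpha|_\infty$ refer to all extensions of this absolute value.

\begin{defn}
Let $L'$ be an algebraic extension of $L$.
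An {\em effective $A$-motive} over $L'$ is a $\tau$-module $M$ over $L'\otimes A$ such that the linearization of $\tau$ is injective, and its cokernel is killed by a power of the ideal $J_0=(a\otimes1-1\otimes a:a\in A)$.
Its {\em Tate module} $V_\qq(M)$ is the representation over $K_\qq$ attached to its $\qq$-adic completion as in Section~\ref{rings}.
\end{defn}

For the motive of a Drinfeld module, this is the usual rational Tate module~\cite{An1}.

\begin{theorem}
\label{main}
Let $\rho:G_L\to\GL_r(K_\qq)$ be continuous, semisimple and finitely ramified.
The following are equivalent:
\begin{enumerate}
\item[(a)] $\rho^{\oplus m}\cong V_\qq(M)$ for some $m\ge1$ and some effective $A$-motive $M$ over a finite purely inseparable extension of $L$.
\item[(b)] $\rho$ satisfies conditions {\rm(i)}, {\rm(ii)} and {\rm(iii)} of the introduction.
\end{enumerate}
In this case $M$ can be taken to be a direct sum of simple motives, and $\delta_k=O(k)$.
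\end{theorem}

Taking the Tate modules of $M$ at other primes gives the first of the following consequences.

\begin{cor}
If $\rho$ satisfies {\rm(i)--(iii)}, there is $m\ge1$ such that for every nonzero prime $\pp$ of $A$, some representation of $G_L$ over $K_\pp$ has Frobenius polynomial $P_x^m$ for almost all $x$.
\end{cor}

\begin{cor}
For a semisimple $\rho$ satisfying {\rm(i)} and {\rm(ii)}, either $\delta_k=O(k)$, or there is $c>1$ with $\delta_k>c^k$ for infinitely many $k$.
\end{cor}

\section{Proofs}
\label{proofs}

The main point is to pass from a finite-dimensional stable subspace to an algebraic matrix of the right rank.
This needs the growth condition a second time, since otherwise $\Phi$ might only be the unit root part of an algebraic matrix.

\begin{lemma}
\label{model}
Suppose $\Fq$ is the constant field of $L$.
Let $\Phi\in\GL_r(R^\dagger)$ have a representation that is irreducible over $E$.
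Suppose $R^\dagger[1/\pi]^r$ contains a nonzero finite-dimensional stable $E$-subspace.
Then there is a square matrix $\Psi$ over $R\otimes E$ with $P_x(\Psi)=P_x(\Phi)$ for almost all $x$.
\end{lemma}

\begin{proof}
Let the columns of the $r\times s$ matrix $G$ be a basis of the subspace.
Then $T_jG=GH_j$ for matrices $H_j$ over $E$.
By~\eqref{expand}, $\Phi G=\sigma(G)H$, where $H=\sum\theta^jH_j$.

The ring $R\otimes E$ is a Dedekind domain contained in the field $\hat L$.
So the kernel of $G$ on $(R\otimes E)^s$ is a direct summand.
Choose an idempotent matrix $e$ over $R\otimes E$ with this kernel, and put $\Psi=\sigma(e)He$.
Then
\begin{equation}
\label{intertwine}
Ge=G,\qquad\Phi G=\sigma(G)\Psi.
\end{equation}
The rows $h\in\hat L^r$ with $hG=0$ form a proper $\tau$-stable subspace, which is zero by irreducibility.
So $G$ has rank $r$.

We claim that $e$ has rank $r$ too.
If not, Cramer's rule gives a nonzero $g_0\in R^\dagger[1/\pi]^s$ with $Gg_0=0$ and $eg_0=g_0$.
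Let $T'_j$ be the adjoint operators of $\Psi$.
By \eqref{expand} and~\eqref{intertwine}, they preserve both of these equations.
Also by~\eqref{intertwine}, $\Psi$ is injective on $e(R\otimes E)^s$.
So $\Psi'\Psi=e$ for some matrix $\Psi'$ over the fraction field of $R\otimes E$.
Hence there is $c>0$ such that
$$\max_j\|T'_jg\|_0=\|\Psi g\|_0\ge c\|g\|_0\qquad\text{whenever }eg=g.$$
Choose successively $g_{n+1}=T'_{j_n}g_n$ with $\|g_n\|_0\ge c^n\|g_0\|_0$.

By the definition of $R^\dagger$, for large $n$ we can write $g_0=g'+g''$, with $\deg g'\le q^n$ and $\|g''\|_0\le|\pi|^{k(n)}$, where $k(n)/n\to\infty$.
Every word of length $n$ maps $g'$ into a nucleus $N$ that does not depend on $n$.
Thus $\dist(g_n,N)\le\|\Psi\|_0^n|\pi|^{k(n)}=o(\|g_n\|_0)$.
Scale the $g_n$ to have norm~$1$.
Since $N$ is finite-dimensional, a subsequence converges to a nonzero $g\in N$.
Then $g\in(R\otimes E)^s$, $Gg=0$ and $eg=g$, contrary to the choice of $e$.
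This proves the claim.

Some $r\times r$ minor of $G$ is nonzero.
Its leading $\pi$-adic coefficient vanishes at only finitely many points.
So for almost all $x$, the matrix $G(x)$ maps the image of $e(x)$ isomorphically onto the fiber of $(R\otimes E)^r$ at $x$.
If $n=\deg x$, then $\Phi_n(x)G(x)=G(x)\Psi_n(x)$ and $\Psi_n(x)=e(x)\Psi_n(x)e(x)$.
Hence $P_x(\Psi)=P_x(\Phi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{algebraic}]
We may replace $\rho$ by its semisimplification, and assume that the hypothesis on $P_x$ holds for all $x\in U$.

\medskip\noindent{\em Case 1:} $\Fq$ is the constant field of $L$.

Apply Proposition~\ref{dagger} to each irreducible summand of $\rho$, and let $\Phi$ be the resulting block diagonal matrix.
The space $B$ of Proposition~\ref{banach} is the direct sum of closed stable subspaces, one for each block.
By parts (1) and~(2) of that proposition, the hypothesis of Theorem~\ref{finite} holds on $B$.
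By part~(3) and Theorem~\ref{finite}, each summand of $B$ contains a nonzero finite-dimensional stable subspace.
Applying Lemma~\ref{model} to each block gives a matrix $\Psi$ over $R\otimes E$ with $P_x(\Psi)=P_x$ for almost all $x$.

The entries of $\Psi$ lie in $R\otimes\Lambda$ for a finitely generated $K$-subalgebra $\Lambda\subset E$.
Choose a $K$-algebra map from $\Lambda$ to a finite extension $K'$ of $K$.
It fixes the polynomials $P_x\in K[X]$, so it gives a $\tau$-module over $R\otimes K'$ with these polynomials.
Viewed over $R\otimes K$, this module has the polynomials $P_x^{[K':K]}$.

\medskip\noindent{\em Case 2:} The constant field of $L$ is $\F_{q^f}$.

Apply the argument of Case~1 with $q^f$ and $K\F_{q^f}$ in place of $q$ and $K$.
It gives a finite extension $K'$ of $K\F_{q^f}$ and a module $M'$ over $R\otimes_{\F_{q^f}}K'$, with a $\sigma^f$-semilinear endomorphism and polynomials $P_x$.
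This ring is one of the $f$ factors of $R\otimes K'$, which $\sigma$ permutes cyclically.
Placing $M',\sigma^*M',\dots,\sigma^{(f-1)*}M'$ on these factors gives a $\tau$-module over $R\otimes K'$ with the same polynomials.
Restrict scalars to $K$ as before.
\end{proof}

We need two more lemmas to turn a $\tau$-module into a motive.
The first is standard.

\begin{lemma}
\label{lattice}
Let finitely many operators act on a finite-dimensional $K$-vector space, and suppose all their products have eigenvalues integral over $A$.
Then they preserve an $A$-lattice.
\end{lemma}

\begin{proof}
We may replace $K$ by a finite extension and $A$ by its integral closure, since a lattice can be intersected with the original space.
So assume that the composition factors are absolutely simple.
On each factor the products span the matrix algebra, by Burnside's theorem, and have traces in $A$.
The trace form is nondegenerate, so their $A$-span is finitely generated, and the factor has a stable lattice.
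In an adapted basis, rescaling the successive blocks clears the finitely many remaining denominators.
\end{proof}

Let $C$ be the curve of $K$.
For $i\in\mathbb Z$, let $\Gamma_i\subset C\times C$ be the graph of the $q^i$-power Frobenius if $i\ge0$, and the transpose of $\Gamma_{-i}$ if $i<0$.

\begin{lemma}
\label{graph}
Let $\Gamma\subset C\times C$ be an irreducible curve.
Suppose that almost all geometric points of $\Gamma$ have coordinates that are conjugate over $\Fq$.
Then $\Gamma=\Gamma_i$ for some $i$.
\end{lemma}

\begin{proof}
With boundedly many exceptions, each point of $\Gamma(\F_{q^n})$ lies on some $\Gamma_i$ with $|i|\le n/2$.
If $\Gamma$ is none of these curves, then $\#(\Gamma\cap\Gamma_i)=O(q^{|i|})$ by B\'ezout's theorem, so $\#\Gamma(\F_{q^n})=O(q^{n/2})$.
This contradicts Weil's estimate for suitable large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
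First assume~(a).
A finite purely inseparable extension of $L$ has the form $L^{1/p^e}$.
Passing to it changes neither the $P_x$ nor the $\delta_k$, so we may assume that $M$ is defined over $L$.
Spread $M$ out over $R\otimes A$.
For almost all $x$ we have $P_x^m=P_x(M)\in A[X]$.
By the binomial series, some $p$-power of $P_x$ then lies in $K[X]$.
Since $K_\qq/K$ is separable, $P_x\in K[X]$, and hence $P_x\in A[X]$.

The divisor of $\det\tau$ is a multiple of the one defined by $J_0$.
Taking norms at $x$ gives the rest of~(i).
The entries of a matrix of $\tau$ have bounded pole order along $\infty$, which gives~(ii).
Finally, localize $M$ at the primes above $\qq$ and choose a basis.
The matrix of $\tau$ and its inverse have entries $f/g$, with $f,g\in R\otimes A$ and $g$ invertible modulo $\qq$, after shrinking $U$.
These have degree $O(k)$ modulo $\qq^k$.
Proposition~\ref{different} gives $\delta_k=O(k)$.

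Now assume~(b).
Theorem~\ref{algebraic} applies, with $D$ a multiple of $\infty$.
It gives an $s\times s$ matrix $\Phi$ over $R\otimes K$ with $P_x(\Phi)=P_x^m\in A[X]$ for all $x\in U$.

\step1 There is a $\tau$-module $M$ over $L\otimes A$, with injective linearization, such that $P_x(M)=P_x^m$ for almost all $x$.

\medskip\noindent
By Proposition~\ref{words}, the words in the adjoint operators of $\Phi$ have integral eigenvalues on a nucleus.
By Lemma~\ref{lattice}, the nucleus contains a stable $A$-lattice $N$.
Let
$$M_0=\{h\in(L\otimes K)^s:hN\subset L\otimes A\}.$$
The nucleus contains the standard basis vectors, so $M_0$ is a lattice over the Dedekind domain $L\otimes A$.
For $h\in M_0$ and $g\in N$, equation~\eqref{expand} gives $\tau(h)g=\sum\theta^j\sigma(hT_jg)$.
Hence $M_0$ is $\tau$-stable.
Let $M$ be the saturation of the span of $\tau^nM_0$ for large $n$.
The linearization of $\tau$ is injective on $M$, and $\tau$ is nilpotent on $M_0/M$.
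After spreading out, $M$ therefore has the required polynomials.

\step2 Over $L\perf$, the cokernel of $\tau$ on $M$ is supported at the maximal ideals $J_i=(a^{q^i}\otimes1-1\otimes a:a\in A)$, $i\in\mathbb Z$.

\medskip\noindent
After shrinking $U$, the support of the cokernel is a finite union of curves in $U\times\Spec A$, each dominating $U$.
If a closed point of it lies over $x$ and $\pp$, then $\pp$ divides $\det(\tau^{\deg x}\mid M_x)$.
This determinant is nonzero, so up to sign it is the leading coefficient of $P_x^m$.
By~(i), $\pp=\pp_x$.
So the image of each of these curves in $C\times C$ satisfies the hypothesis of Lemma~\ref{graph}, and the claim follows.

\step3 The cokernel can be moved to $J_0$.

\medskip\noindent
On $L\perf\otimes A$, the map $\sigma$ is an automorphism taking $J_{i-1}$ to $J_i$.
The $J_i$ are distinct, and none lies above a nonzero prime of $A$.
Let $M_i$ be the localization of $M$ at $J_i$.
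Then $\tau M_{i-1}\subset M_i$, with equality for $|i|>k$, say.
Define a lattice $M'$ which agrees with $M$ away from the $J_i$ by
$$M'_i=\tau^{i+k+1}M_{-k-1}\quad(i<0),\qquad M'_i=\tau^{i-k}M_k\quad(i\ge0).$$
Only finitely many localizations have changed.
We have $\tau M'_{i-1}=M'_i$ for $i\ne0$.
Also $\tau M'_{-1}\subset M'_0$, because $\tau^{2k+1}M_{-k-1}\subset M_k$.
So $M'$ is an effective $A$-motive, with the same $\qq$-adic completion as $M$.
It is defined over a finite subextension of $L\perf/L$.

\step4 Condition (a) holds.

\medskip\noindent
Replace $M'$ by the direct sum of the quotients in a maximal chain of saturated $\tau$-stable submodules.
These quotients are simple effective $A$-motives.
By Stalder's theorem~\cite[Theorem~1.1]{St}, a semisimple $A$-motive over a finitely generated field has semisimple Tate modules at all primes other than the characteristic.
Thus $V_\qq(M')$ and $\rho^{\oplus m}$ are semisimple, and they have the same Frobenius polynomials at almost all $x$.
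They are isomorphic, by the theorems of Chebotarev and Brauer--Nesbitt.
\end{proof}

\section{Compatible systems and Drinfeld modules}
\label{drinfeld}

Let $k_x$ be the residue field of $x$.
The Frobenius eigenvalues $\alpha_1,\dots,\alpha_r$ of a Drinfeld module of rank $r$ over $k_x$ are integral over $A$ and satisfy
\begin{equation}
\label{type}
|\alpha_i|_\infty^r=\#k_x,\qquad(\alpha_1\cdots\alpha_r)=\pp_x^{[k_x:A/\pp_x]}.
\end{equation}
The next theorem is a global converse.
Here no multiplicity is needed.

\begin{theorem}
For each nonzero prime $\pp$ of $A$, let $\rho_\pp:G_L\to\GL_r(K_\pp)$ be continuous and finitely ramified.
Suppose there are polynomials $P_x\in A[X]$, with reciprocal roots satisfying~\eqref{type}, such that for each $\pp$ we have $\det(1-X\rho_\pp(F_x))=P_x$ for almost all $x$.
Suppose also that one member $\rho_\qq$ is absolutely irreducible and subexponential.
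Then there is a Drinfeld $A$-module $\phi$ of rank $r$, over a finite purely inseparable extension of $L$, with $V_\pp(\phi)\cong\rho_\pp$ for all $\pp$.
\end{theorem}

\begin{proof}
Taking a simple summand in Theorem~\ref{main} gives a simple motive $M$ with $V_\qq(M)\cong\rho_\qq^{\oplus m}$ for some $m$.
By Stalder's theorem, $V_\pp(M)\cong(\rho_\pp^{\mathrm{ss}})^{\oplus m}$ for all $\pp$.
Let $\mathcal D$ be the division algebra $\End(M)\otimes_AK$.
The Tate conjecture (\cite{Tag}, \cite{Tam}, \cite[Theorem~1.2]{St}) says that
$$\mathcal D^{\mathrm{op}}\otimes_KK_\pp\cong\End_{G_L}V_\pp(M)\cong\mathrm M_m(\End_{G_L}\rho_\pp^{\mathrm{ss}}).$$
Taking $\pp=\qq$ shows that $\mathcal D$ is central of dimension $m^2$.
Counting dimensions then shows that $\End_{G_L}\rho_\pp^{\mathrm{ss}}=K_\pp$ for every $\pp$.
So every $\rho_\pp$ is irreducible, and $\mathcal D$ splits at every place other than $\infty$.
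By the Albert--Brauer--Hasse--Noether theorem, $\mathcal D$ is split.
Hence $m=1$.

Now work over $L\perf$, and view $M$ as a $t$-motive for some nonconstant $t\in A$.
The second condition in~\eqref{type} shows that $M/\tau M$ has dimension~$1$.
The first shows that almost all reductions of $M$ have only positive weights.
The Newton polygon at $\infty$ is constant on a dense open subset of the base \cite[\S7]{HV}, so $M$ has only positive weights.
An effective $t$-motive with positive weights is finitely generated over $L\perf\{\tau\}$ \cite[\S5]{Tae}.
Its torsion submodule is finite-dimensional and $A$-stable, hence zero.
So $M$ is free over $L\perf\{\tau\}$, of rank $\dim M/\tau M=1$.
The action of $A$ on a generator defines the required $\phi$.
\end{proof}

\section{An example of exponential growth}

Let $A=\Fq[t]$ and $\qq=(t)$, and let $L=\Fq(\theta)$, with $t$ mapping to $\theta$.

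\begin{prop}
There are uncountably many semisimple representations $\rho:G_L\to\GL_2(K_\qq)$, unramified outside $\infty$, that satisfy {\rm(i)} and {\rm(ii)}, have $\delta_k=O(kq^k)$, and have no multiple coming from an effective $A$-motive over $L\perf$.
\end{prop}

\begin{proof}
Let $n\ge1$.
We first show that every class in $1+t\OO$ modulo $t^n$ contains an element $u$ for which $u+u^{-1}$ is a polynomial of degree at most $4n$.
Choose $u_1$ in the class with $v(u_1-1)\le n$, so that $v(u_1-u_1^{-1})\le2n$.
Let $a$ be the truncation of $u_1+u_1^{-1}$ modulo $t^{4n+1}$.
By Hensel's lemma, $u^2-au+1$ has a root congruent to $u_1$ modulo $t^{2n+1}$.

Let $\chi$ be the character of $\Phi=\prod_{k\ge1}(1+t^kf_k)$, where the $f_k\in\Fq[\theta]$ are chosen inductively as follows.
The value $\chi(F_x)$ is the norm of $\Phi(x)$, and the $k$-th factor multiplies it by $1+t^k\Tr f_k(x)$ modulo $t^{k+1}$.
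For $x$ of degree $n$, the factors with $k<n$ determine $\chi(F_x)$ modulo $t^n$.
Choose $u_x$ in this class as above.
By prescribing $f_k(x)$ for each $k\ge n$, we arrange that $\chi(F_x)=u_x$.
We may also prescribe $\Tr f_k$ freely at one point of degree $k+1$.
All of this is possible with $\deg f_k<q^{k+2}$.

The representation $\rho=\chi\oplus\chi^{-1}$ has $P_x=1-(u_x+u_x^{-1})X+X^2$, so it satisfies (i) and~(ii).
Proposition~\ref{different} gives $\delta_k=O(kq^k)$.
The free choices yield uncountably many $\chi$, whereas there are only countably many effective $A$-motives over $L\perf$.
\end{proof}

\section{Questions}

The bound~(ii) enters through the product formula, and we do not know whether it follows from the other conditions.

\begin{question}
Do conditions (i) and (iii) imply (ii)?
\end{question}

The example shows that some exponential rate of growth is too fast.
It leaves room for a threshold.

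\begin{question}
For given $r$ and $b$, is there $c>1$ such that Theorem~\ref{main} remains true with (iii) replaced by $\delta_k=O(c^k)$?
\end{question}

Theorem~\ref{finite} makes no reference to the base, and Anderson's trace formula holds for smooth affine varieties of any dimension.
Lemma~\ref{traceone} and the construction of the motive use that the base is a curve.

\begin{question}
Is there a version of Theorem~\ref{main} over all finitely generated extensions of $K$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Am} S. A. Amitsur, On the characteristic polynomial of a sum of matrices, {\em Linear and Multilinear Algebra} {\bf 8} (1980), 177--182.

\bibitem{An1} G. W. Anderson, $t$-motives, {\em Duke Math. J.} {\bf 53} (1986), 457--502.

\bibitem{An2} G. W. Anderson, An elementary approach to $L$-functions mod $p$, {\em J. Number Theory} {\bf 80} (2000), 291--303.

\bibitem{Bo} G. B\"ockle, Algebraic Hecke characters and strictly compatible systems of abelian mod $\mathfrak p$ Galois representations over global fields, {\em Manuscripta Math.} {\bf 140} (2013).

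\bibitem{BP} G. B\"ockle and R. Pink, {\em Cohomological theory of crystals over function fields}, EMS Tracts in Math. 9, 2009.

\bibitem{Bu} K. Buzzard, Eigenvarieties, in {\em $L$-functions and Galois representations}, Cambridge Univ. Press, 2007, 59--120.

\bibitem{Ch} G. Christol, Ensembles presque p\'eriodiques $k$-reconnaissables, {\em Theoret. Comput. Sci.} {\bf 9} (1979), 141--145.

\bibitem{Dw} B. Dwork, On the rationality of the zeta function of an algebraic variety, {\em Amer. J. Math.} {\bf 82} (1960), 631--648.

\bibitem{DS} B. Dwork and S. Sperber, Logarithmic decay and overconvergence of the unit root and associated zeta functions, {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 24} (1991), 575--604.

\bibitem{Fl} M. Fliess, Matrices de Hankel, {\em J. Math. Pures Appl.} {\bf 53} (1974), 197--222.

\bibitem{Fo1} J.-M. Fontaine, Il n'y a pas de vari\'et\'e ab\'elienne sur $\mathbb Z$, {\em Invent. Math.} {\bf 81} (1985), 515--538.

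\bibitem{Fo2} J.-M. Fontaine, Repr\'esentations $p$-adiques des corps locaux I, in {\em The Grothendieck Festschrift II}, Birkh\"auser, 1990, 249--309.

\bibitem{FM} J.-M. Fontaine and B. Mazur, Geometric Galois representations, in {\em Elliptic curves, modular forms, and Fermat's last theorem}, Int. Press, 1995, 41--78.

\bibitem{GL} A. Genestier and V. Lafforgue, Th\'eorie de Fontaine en \'egales caract\'eristiques, {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 44} (2011), 263--360.

\bibitem{HK} U. Hartl and W. Kim, Local shtukas, Hodge--Pink structures and Galois representations, in {\em $t$-motives: Hodge structures, transcendence and other motivic aspects}, EMS, 2020; arXiv:1512.05893.

\bibitem{HV} U. Hartl and E. Viehmann, The Newton stratification on deformations of local $G$-shtukas, {\em J. reine angew. Math.} {\bf 656} (2011), 87--129.

\bibitem{Ka} N. M. Katz, $p$-adic properties of modular schemes and modular forms, in Lecture Notes in Math. 350, Springer, 1973, 69--190.

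\bibitem{Kh} C. Khare, Compatible systems of mod $p$ Galois representations and Hecke characters, {\em Math. Res. Lett.} {\bf 10} (2003), 71--83.

\bibitem{KM} J. Kramer-Miller, The monodromy of $F$-isocrystals with log-decay, arXiv:1612.01164.

\bibitem{Po} B. Poonen, Fractional power series and pairings on Drinfeld modules, {\em J. Amer. Math. Soc.} {\bf 9} (1996), 783--812.

\bibitem{Sen} S. Sen, Ramification in $p$-adic Lie extensions, {\em Invent. Math.} {\bf 17} (1972), 44--50.

\bibitem{Se} J.-P. Serre, Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques, {\em Publ. Math. IH\'ES} {\bf 12} (1962), 69--85.

\bibitem{St} N. Stalder, The semisimplicity conjecture for $A$-motives, {\em Compositio Math.} {\bf 146} (2010), 561--598.

\bibitem{Tae} L. Taelman, Artin $t$-motifs, {\em J. Number Theory} {\bf 129} (2009), 142--157.

\bibitem{Tag} Y. Taguchi, The Tate conjecture for $t$-motives, {\em Proc. Amer. Math. Soc.} {\bf 123} (1995), 3285--3287.

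\bibitem{TW} Y. Taguchi and D. Wan, $L$-functions of $\varphi$-sheaves and Drinfeld modules, {\em J. Amer. Math. Soc.} {\bf 9} (1996), 755--781.

\bibitem{Tam} A. Tamagawa, Generalization of Anderson's $t$-motives and Tate conjecture, {\em S\=urikaisekikenky\=usho K\=oky\=uroku} {\bf 884} (1994), 154--159.

\end{thebibliography}

\end{document}
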